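\documentclass[10pt,oneside]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill\rule{1.5mm}{1.5mm}\medskip}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Reg}{\mathrm{Reg}\,}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\begin{center}
{\LARGE\textbf{Approximation of analytic sets in Runge domains by
algebraic sets}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be an analytic subset of pure dimension $k<m$ of a Runge domain
$\Omega\subset\C^m$. We show that $X$ is a limit of algebraic sets if
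$\Omega$ is contractible or if $2k\le m$. More generally, under a
topological condition on the singular locus, which holds whenever
$2\dim\Sing X\le m$, the set $X$ is such a limit if and only if its
complex cobordism class vanishes on relatively compact subsets of
$\Omega$. Both bounds on the dimension are sharp.
\end{abstract}

\section{Introduction}

The theorems of Runge and Oka--Weil have many geometric extensions (see
\cite{DLS}, \cite{Lem}). Here we ask when an analytic set $X$ of pure
dimension $k<m$ in a Runge domain $\Omega\subset\C^m$ is a limit, in the
sense of holomorphic chains, of algebraic sets of the same dimension.
Bilski proved that this is so if $\Omega=U\times\C^{m-k}$ and $X$ has
proper projection onto $U$ \cite{B1}, and later that analytic subsets of
$\C^{m-1}\times\{0\}$ can be approximated in $\C^m$ \cite{B2}. Adamus and
Bilski \cite{AB} approximated an arbitrary $X$ by Nash sets. However, a
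Nash set consists only of some branches of an algebraic set, and the other
branches may also pass through $\Omega$.

Our purpose is to remove the hypothesis on the projection and to identify
the obstruction which then appears. Under a condition on $\Sing X$,
satisfied whenever $2\dim\Sing X\le m$, we prove that $X$ is a limit of
algebraic sets if and only if the complex cobordism class of a resolution
of $X$ vanishes on relatively compact subsets of $\Omega$
(Theorem~\ref{main}). In particular, this settles the question for
submanifolds and for sets with isolated singularities.

For sets with arbitrary singularities we deduce that approximation is
possible if compact subsets of $\Omega$ can be deformed away from $X$. This
covers both theorems of Bilski and all analytic subsets of contractible
(for example convex) Runge domains. Approximation is also possible in every
Runge domain if $2k\le m$ (Corollary~\ref{co1}). If $2k\le m+2$, the
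integral cohomology class of $X$ is the only obstruction. Together with
the classical case of hypersurfaces, this gives a complete answer for
$m\le6$ (Corollary~\ref{co2}). Examples~\ref{ex1} and \ref{ex2} show that
none of these three inequalities on dimensions can be weakened. We do not
obtain a criterion valid for all singular sets with $(m+3)/2\le k\le m-2$,
where the singular locus can carry obstructions of its own.

The idea is to represent $X$ as the set of parameters for which an
overdetermined system of polynomial equations has a solution on a fixed
projective variety, and then to approximate the coefficients. A
null-cobordism gives a system of continuous equations. We make these
polynomial by Vassiliev's method of simplicial resolutions \cite{Va}
(compare the h-principle of Aumonier \cite{Au}), and we make the
coefficients holomorphic by Gromov's Oka principle \cite{Gr}, \cite{FP},
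\cite{Fo}. The projective variety is supplied by \cite{B2}. Unoriented
cobordism plays an analogous role in real algebraic approximation (see
\cite{Be} and the references there).

Section~\ref{prel} collects the tools. The results are stated and proved in
Section~\ref{proofs}.

\section{Preliminaries}\label{prel}

\subsection{Holomorphic chains}

A positive $k$-chain in an open set $W\subset\C^m$ is a locally finite sum
of irreducible $k$-dimensional analytic sets with positive integer
coefficients. An analytic set of pure dimension is regarded as a chain with
all coefficients equal to one. Chains converge if their currents of
integration do, which is equivalent to the definition in \cite{B1}. We call
a chain \emph{approximable} if it is a limit of restrictions to $W$ of
positive algebraic chains. We use the following standard facts (see
\cite{Ch}, \cite{Tw}).

\begin{itemize}
\item[(C1)] The convergence of positive chains is metrizable. A limit of
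approximable chains is approximable, and so is a chain whose restrictions
to all relatively compact open sets are approximable.
\item[(C2)] If positive chains converge to an analytic set $X$, then so do
their supports. Thus an approximable set is a limit of algebraic
\emph{sets}. The supports eventually miss any compact set disjoint from
$X$, and near a compact subset of $\Reg X$ they are eventually manifolds
converging smoothly to $X$.
\item[(C3)] Let $E$ be an analytic set of pure dimension $k+n$, and let $u$
be a holomorphic map to $\C^n$ whose zero set on $E$ has pure dimension
$k$. Proper intersection defines the \emph{zero chain} of $u$ on $E$. It
depends continuously on $E$ and $u$, and does not change if $u$ is locally
multiplied by an invertible holomorphic matrix. It has coefficient one
along a component on which $u|_{\Reg E}$ is generically a submersion.
\end{itemize}

\subsection{Runge domains}

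A Runge domain is a pseudoconvex open set $\Omega\subset\C^m$, possibly
disconnected, such that polynomials are dense in $\mathcal O(\Omega)$.
Every compact subset of $\Omega$ lies in a regular sublevel set
$K\subset\Omega$ of a strictly plurisubharmonic Morse exhaustion of $\C^m$
(\cite{Ho}, Theorems 2.6.11 and 2.7.3). Since $\C^m$ is obtained from $K$
by attaching cells of dimension at most $m$,
\begin{equation}\label{van}
H^i(K;G)=0\quad\mbox{for all $i\ge m$ and all abelian groups $G$.}
\end{equation}

The next result is due to Bilski \cite{B2}. It also follows from
\cite[Theorem 1.1]{AB} and \cite[Proposition 3.2]{B1}.

\begin{theorem}\label{bil}
If $P$ is an analytic subset of $\C^N$ of pure dimension, then
$P\times\{0\}$ is approximable in $\C^{N+1}$.
\end{theorem}

We call an analytic subset $S$ of $\Omega$ \emph{avoidable} if for every
compact $K\subset\Omega$ there is a continuous map
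$K\times S\to\C^m\setminus\{0\}$ which coincides with $(x,y)\mapsto y-x$
outside a compact set. The empty set is avoidable, and so is an analytic
subset of an avoidable set.

\begin{lemma}\label{avoid}
An analytic subset $S$ of a Runge domain $\Omega\subset\C^m$ is avoidable
in each of the following cases:\\
(a) for every compact $K\subset\Omega$ the inclusion $K\to\Omega$ is
homotopic to a map into $\Omega\setminus S$,\\
(b) $2\dim S\le m$.
\end{lemma}

\noindent\textit{Proof.} (a) Let $h_t$ be the homotopy, with $h_0$ the
inclusion. Choose a compactly supported function $\chi:\Omega\to[0,1]$
equal to $1$ on all the sets $h_t(K)$, and take $y-h_{\chi(y)}(x)$.

(b) Enlarge $K$ so that (\ref{van}) holds. Triangulate $S$, and let $S_0$
be a subcomplex disjoint from $K$ and containing all but finitely many
simplices. The obstructions to extending $y-x$ without zeros from
$K\times S_0$ to $K\times S$ lie in the groups
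$H^i(K\times S,K\times S_0;\pi_{i-1}(S^{2m-1}))$, $i\ge2m$. These vanish by
(\ref{van}), because the simplices of $S$ have dimension at most $m$.\qed

\subsection{Complex cobordism and local maps}

For an open set $U\subset\C^m$, the group $MU^{2p}(U)$ consists of the
bordism classes of stably complex manifolds of real dimension $2(m-p)$
with a proper map to $U$ (see \cite{Q}). If $p>0$, then $MU^{2p}(\C^m)=0$.
Resolutions of singularities are always assumed to be proper and
biholomorphic over the regular locus. A resolution of an analytic set
$X\subset U$ of pure codimension $p$ defines a class in $MU^{2p}(U)$, whose
image in $H^{2p}(U;\Z)$ is the cohomology class of $X$.

A \emph{local map} on a locally compact space $A$ is a continuous map from
an open subset of $A$ to $\R^j$ with compact zero set. Two local maps are
\emph{equivalent} if they are the restrictions to $A\times\{0\}$ and
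$A\times\{1\}$ of a local map on $A\times[0,1]$. (Such a deformation is
known as an otopy.) This is an equivalence relation, and the class of a
local map depends only on its germ along the zero set. A local map is
\emph{null} if it is equivalent to one without zeros.

\begin{lemma}\label{desusp}
Let $A$ be a locally finite polyhedron of dimension at most $2j-4$. Let $f$
be a null local map on $A$ with values in $\R^j$, whose zero set $Z$ is a
subpolyhedron of dimension at most $j-2$. Then there is a continuous map
$u:A\to\R^j$ which equals $f$ near $Z$, has no other zeros, and is a
nonzero constant outside a compact set.
\end{lemma}

\noindent\textit{Proof.} Write $S^j=\R^j\cup\{\infty\}$. Divide a
deformation of $f$ to a map without zeros by a cut-off function which is
$1$ near its zero set and $0$ on $A\times\{1\}$. Then compose with a
homeomorphism of $S^j$ which is the identity near $0$ and sends $\infty$ to
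a point $e\in\R^j\setminus\{0\}$. We obtain a homotopy $c_t:A\to S^j$ such
that $c_0=f$ near $Z$, $c_0^{-1}(0)=Z$, $c_1=e$, and $c_t=e$ on a
subpolyhedron $A_0$ with relatively compact complement.

Let $N$ be a small regular neighborhood of $Z$. As $\dim Z+1<j$, we may
modify the homotopy, keeping it fixed on $A_0$ and at $t=0,1$, so that
$c_t(N)\subset\R^j$. Hence the restriction of $c_0$ to
$A\setminus\mathrm{Int}\,N$ can be deformed in $S^j$, relative to
$\partial N\cup A_0$, into $\R^j$. This restriction takes values in
$S^j\setminus\{0\}$. The inclusion of pairs
$(S^j\setminus\{0\},\R^j\setminus\{0\})\subset(S^j,\R^j)$ induces on
homotopy fibers the suspension map from $S^{j-1}$ to the loop space of
$S^j$, which is $(2j-3)$-connected by Freudenthal's theorem. So the
restriction can also be deformed in $S^j\setminus\{0\}$, relative to
$\partial N\cup A_0$, into $\R^j\setminus\{0\}$. The resulting map,
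extended by $f$ on $N$, is $u$.\qed

\subsection{Continuous and holomorphic sections}

\begin{lemma}\label{mich}
Let $L$ be a compact metric space of dimension at most $l$, and let
$\Gamma$ be a closed convex subset of a Banach space. If
$\mathcal G\subset L\times\Gamma$ is open and its fibers over $L$ are
nonempty and $(l-1)$-connected, then $\mathcal G\to L$ has a continuous
section.
\end{lemma}

This is a case of Michael's selection theorem \cite[Theorem 1.2]{Mi}:
$\mathcal G$ is completely metrizable, and its fibers form a lower
semicontinuous, equi-locally contractible family of closed subsets.

\begin{lemma}\label{oka}
Let $W$ be a Stein manifold and let $B$ be an analytic subset of
$W\times\C^q$ whose fibers over $W$ have dimension at most $q-2$. Suppose
that for every analytic $T\subset W$ the closure $B_T$ of
$B\cap(T\times\C^q)$ in $W\times\PP^q$ is analytic. If
$(W\times\C^q)\setminus B\to W$ has a continuous section, then it has a
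holomorphic section.
\end{lemma}

\noindent\textit{Proof.} We have $\dim B_T\le\dim T+q-2$. So the points of
$T$ over which the fiber of $B_T$ has dimension greater than $q-2$ form an
analytic set of dimension less than $\dim T$. By descending induction we
get analytic sets $W=T_0\supset T_1\supset\dots\supset T_l=\emptyset$ such
that $T_i\setminus T_{i+1}$ is a manifold over which the fibers of
$B_{T_i}$ have codimension at least two in $\PP^q$. Locally over such a
manifold, the complement of $B$ admits a fiber dominating spray
(\cite{FP}, proofs of Theorem 1.7 and Corollary 1.8). For a submersion onto
a Stein space which admits such sprays locally over each stratum, every
continuous section is homotopic to a holomorphic one
\cite[Theorem 8.3]{Fo}.\qed

\section{Approximation of analytic sets}\label{proofs}

Our main result reads as follows.

\begin{theorem}\label{main}
Let $\Omega$ be a Runge domain in $\C^m$, let $X$ be an analytic subset of
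$\Omega$ of pure dimension $k=m-p<m$, and let $\tilde X\to X$ be a
resolution. Assume that $\Sing X$ is avoidable, which is the case if
$2\dim\Sing X\le m$. Then the following are equivalent:\\
(i) there are algebraic subsets $X_\nu$ of $\C^m$ of pure dimension $k$
such that $\{X_\nu\cap\Omega\}$ converges to $X$ in the sense of
holomorphic chains,\\
(ii) the class of $\tilde X$ in $MU^{2p}(U)$ is zero for every open
$U\subset\subset\Omega$.
\end{theorem}

The proof has two parts. The proposition below shows that it is enough to
describe $X$ by equations which are holomorphic near their zeros and merely
continuous elsewhere. Afterwards we construct such equations from a
null-cobordism.

\begin{proposition}\label{prop}
Let $W$ be a Runge domain in $\C^m$, let $P$ be an analytic subset of
$\C^N$ of pure dimension $r$, and let $n\ge r+2$. Let
$u:W\times P\to\C^n$ be a continuous map such that\\
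(a) $u$ is holomorphic near its zero set $Z$, and $Z$ has pure dimension
$m+r-n$,\\
(b) $u$ is a nonzero constant outside $W\times P_0$ for some compact
$P_0\subset P$.\\
Then the direct image in $W$ of the zero chain of $u$ is approximable.
\end{proposition}

\noindent\textit{Proof of Proposition \ref{prop}.} By (C1) we may shrink
$W$, that is, replace it finitely many times by an arbitrarily large
relatively compact Runge subdomain. Let $\mathcal I$ be the coherent ideal
sheaf generated by the components of $u$ near $Z$ and by $1$ elsewhere. A
holomorphic map congruent to $u$ modulo $\mathcal I^2$ is, near each point
of $Z$, the product of $u$ and a holomorphic matrix equal to the identity
on $Z$. Hence it has the same zero chain near $Z$.

\begin{claim}\label{cl1}
We may assume that $P$ is algebraic.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl1}.} After increasing $N$,
Theorem~\ref{bil} gives algebraic sets $P_\nu$ of pure dimension $r$
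converging to $P$. By Cartan's Theorem B there is a holomorphic map
$u':W\times\C^N\to\C^n$ whose restriction to $W\times P$ is congruent to
$u$ modulo $\mathcal I^2$. Near $Z$, convex combinations of $u$ and $u'$
vanish only on $Z$, so we may assume that $u=u'$ there. By Tietze's
theorem, extend $u$ to $W\times\C^N$ so that it equals $u'$ near $Z$ and is
constant outside the product of $W$ and a ball. Shrink $W$. For large $\nu$
the zeros of $u$ on $W\times P_\nu$ lie where $u=u'$, and
$u|_{W\times P_\nu}$ satisfies (a) and (b). By (C3) the zero chains
converge. As they lie over a fixed ball of $\C^N$, so do their direct
images. Now apply (C1).\qed

\noindent\textit{Proof of Proposition \ref{prop} (continuation).} Let
$\overline P$ be the closure of $P$ in $\PP^N$, let $y_0=0$ be the
hyperplane at infinity, and let $H_d$ be the space of forms of degree $d$.
Extend $\mathcal I$ by the unit ideal, and $u$ by its constant value, to
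$W\times\overline P$. Shrink $W$. By Theorems A and B for $W\times\PP^N$
(see \cite{GR}), there are an integer $d_0$ and holomorphic maps
$h_1,\dots,h_s:W\to H_{d_0}$ and $\lambda_0:W\to H_{d_0}^n$ such that, on
$W\times\overline P$, the $h_i$ generate $\mathcal I^2(d_0)$ and
$\lambda_0\equiv y_0^{d_0}u$ modulo $\mathcal I^2(d_0)$.

Put $d=d_0+m$. Let $\mathcal C$ be the Banach space of $s$-tuples of
continuous sections of $\mathcal O(m)^n$ over $\overline P$, and let
$\Sigma\subset\mathcal C$ be the finite-dimensional subspace of tuples
given by forms of degree $m$. For $x\in W$ and $\sigma\in\mathcal C$ define
a section of $\mathcal O(d)^n$ over $\overline P$ by
$$F(x,\sigma)=y_0^m\lambda_0(x)+\sum_{i=1}^s h_i(x)\sigma_i .$$
Its zeros in $Q_x=\{y\in\overline P:(x,y)\notin Z\}$ will be called
\emph{extra zeros}. We record two properties.
\begin{itemize}
\item[(F1)] Near each point of $Z$ we have
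$|F/y_0^d-u|\le\mathrm{const}\,|u|^2$, uniformly for bounded $\sigma$.
Therefore the set of $(x,\sigma,y)$ such that $y$ is an extra zero is
closed in $W\times\mathcal C\times\overline P$. In particular, having no
extra zeros is an open condition on $(x,\sigma)$.
\item[(F2)] Fix $x\in W$, $\tau\in\mathcal C$ and at most $m+1$ distinct
points of $Q_x$. The affine map sending $\sigma\in\Sigma$ to the values of
$F(x,\sigma+\tau)$ at these points is surjective. Indeed, the $h_i(x)$ have
no common zero in $Q_x$, and forms of degree $m$ take arbitrary values at
$m+1$ points.
\end{itemize}
Our goal is a holomorphic map $\sigma:W\to\Sigma$ such that no
$F(x,\sigma(x))$ has extra zeros.

We first find a continuous map $\tau:W\to\mathcal C$ with this property. We
may assume that the constant in (b) is $(1,0,\dots,0)$. Choose linear forms
$l_1,\dots,l_r$ without common zeros on $\overline P\cap\{y_0=0\}$, and a
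continuous function $\chi$ on $\overline P$ equal to $0$ near $P_0$ and to
$1$ at infinity. The section
$$g=y_0^du+\chi\cdot(0,l_1^d,\dots,l_r^d,0,\dots,0)$$
vanishes exactly on $Z$. Locally on $W\times\overline P$, the difference
$g-y_0^m\lambda_0$ is a combination of the $h_i$ with continuous
coefficients. A partition of unity gives $\tau$ with
$F(x,\tau(x))=g(x,\cdot)$.

\begin{claim}\label{cl2}
For every compact $L\subset W$ there is a continuous map
$\sigma:L\to\Sigma$ such that no $F(x,\sigma(x))$ has extra zeros.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl2}.} By (F1), the
Stone--Weierstrass theorem and a partition of unity on $L$, we may assume
that $\tau(x)$ is semialgebraic on $\overline P$ for every $x\in L$. Put
$A=\Sigma\times[0,\infty)$, $D=\dim_{\R}\Sigma$ and $\ell=m+1$. Fix
$x\in L$. For $a=(\sigma,t)\in A$ let $E(a)$ be the set of extra zeros of
$F(x,\sigma+t\tau(x))$. Put
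$$\Delta=\{a\in A:E(a)\ne\emptyset\},\qquad V=V_x=A\setminus\Delta .$$
Then $\Delta$ is closed and semialgebraic, and $V$ is a manifold with
boundary $\partial V=V\cap\{t=0\}$ which contains $(0,1)$. We show that
$(V,\partial V)$ is $2m$-connected.

By (F2), for $j\le\ell$ the set of tuples $(a,y^1,\dots,y^j)$ with distinct
$y^i\in E(a)$ has real dimension at most
\begin{equation}\label{dim}
D+1+2rj-2nj\le D+1-4j .
\end{equation}
For $j=1$ this shows that $\Delta$ has codimension at least $4$ in $A$, and
the same count applies in $\{t=0\}$. So $V$ and $\partial V$ are nonempty,
connected and simply connected.

Using a real Veronese map, choose a semialgebraic embedding $\iota$ of
$\overline P$ in a Euclidean space such that the images of any $2\ell$
distinct points are affinely independent. For $j\le\ell$ let $R_j$ be the
set of pairs $(a,z)$ such that $z$ is a convex combination of at most $j$
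points of $\iota(E(a))$. Put $R_0=\emptyset$ and $R=R_\ell$. By (F1) the
$R_j$ are closed semialgebraic sets and $R\to\Delta$ is proper. By (F2),
$R_j\setminus R_{j-1}$ is a fiber bundle over
$$\{\mbox{$j$-element subsets of }Q_x\}\times[0,\infty),$$
whose fiber is the product of an affine space and an open simplex. It is
therefore homeomorphic to the product of a locally compact space with
$[0,\infty)$, and its integral cohomology with compact supports vanishes.
By induction on $j$ we get $H_c^*(R)=0$.

Let $\Delta'$ be the closure of the set of $a$ for which $E(a)$ has at
least $\ell$ elements, and let $R'$ be its preimage in $R$. By (\ref{dim}),
$\dim\Delta'\le D+1-4\ell$. Moreover $\dim R'\le D-3\ell$. Indeed, a point
of $R'$ with $\#E(a)\ge\ell$ is described by a tuple
$(a,y^1,\dots,y^\ell)$ and $\ell-1$ barycentric coordinates, while the
remaining fibers over $\Delta'$ are simplices of dimension less than
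$\ell-1$. The map $R\setminus R'\to\Delta\setminus\Delta'$ is proper and
its fibers are simplices. By the Vietoris--Begle theorem and the exact
sequences of the two pairs,
$$H^i_c(\Delta)\cong H^i_c(\Delta\setminus\Delta')\cong
H^i_c(R\setminus R')\cong H^i_c(R)=0\quad\mbox{for }i\ge D-3\ell+2 .$$
Since $H_c^*(A)=0$, Lefschetz duality gives
$$H_j(V,\partial V)\cong H_c^{D+1-j}(V)\cong H_c^{D-j}(\Delta)=0
\quad\mbox{for }j\le 3\ell-2 .$$
By the relative Hurewicz theorem, $(V,\partial V)$ is $2m$-connected.

Let $\Gamma$ be the convex set of paths in $A$ from $(0,1)$ to
$\Sigma\times\{0\}$, and let $\mathcal G$ be the set of
$(x,\gamma)\in L\times\Gamma$ such that $\gamma$ lies in $V_x$. It is open
by (F1), and we have just shown that its fibers are nonempty and
$(2m-1)$-connected. Lemma~\ref{mich} gives a continuous section. The end
points of its paths define $\sigma$.\qed

\noindent\textit{Proof of Proposition \ref{prop} (end).} Shrink $W$ so that
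the map of Claim~\ref{cl2} is defined on $W$. Identify $\Sigma$ with
$\C^q$, and let $B\subset W\times\Sigma$ be the set of $(x,\sigma)$ such
that $F(x,\sigma)$ has an extra zero. It is analytic by (F1) and Remmert's
proper mapping theorem. By (F2) its fibers have dimension at most
$q+r-n\le q-2$. Let $T\subset W$ be analytic. As $F$ is affine in $\sigma$,
the set of $(x,\sigma,y)$ with $x\in T$ and $y$ an extra zero is a
difference of two analytic subsets of $W\times\PP^q\times\overline P$. Its
closure is analytic and projects onto $B_T$, so $B_T$ is analytic. By
Lemma~\ref{oka} we may take $\sigma$ to be holomorphic.

Now $\lambda(x)=F(x,\sigma(x))$ is given by a holomorphic map
$W\to H_d^n$. It vanishes on $W\times\overline P$ exactly along $Z$, and it
has the same zero chain as $u$. Let $\lambda_\nu:\C^m\to H_d^n$ be
polynomial maps converging to $\lambda$ on $W$, and shrink $W$ once more.
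For large $\nu$ the zeros of $\lambda_\nu$ on $W\times\overline P$ lie over
a fixed compact subset of $P$ and have pure dimension $m+r-n$. By (C3) the
zero chains converge to that of $u$. They are restrictions of algebraic
chains of $\C^m\times\overline P$. Since $\overline P$ is projective, their
direct images are restrictions of algebraic chains of $\C^m$, and these
converge as required.\qed

\noindent\textit{Proof of Theorem \ref{main}.} Fix an open
$U\subset\subset\Omega$. We begin by representing the class of $\tilde X$
away from the singularities. Apply the definition of avoidability to
$\overline U\times\Sing X$. By Tietze's theorem and a small generic smooth
perturbation, we get a smooth map $v:\C^m\times\Omega\to\C^m$ such that
$v(x,y)-(y-x)$ has compact support and
\begin{itemize}
\item[($*$)] $v$ has no zeros on $\overline U\times\Sing X$, and its
restriction to $\C^m\times\Reg X$ is a submersion at all zeros lying over
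$\overline U$.
\end{itemize}
The zero set $Y$ of $v$ on $U\times X$ is a framed submanifold of the
complex manifold $U\times\Reg X$. Thus it is stably complex, and it is
proper over $U$.

\begin{claim}\label{cl3}
$Y$ and $\tilde X$ have the same class in $MU^{2p}(U)$.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl3}.} Pull back $(1-t)(y-x)+tv$ to
$U\times\tilde X\times[0,1]$. Its zero set is proper over $U$. At $t=0$ it
is the graph of $\tilde X\to\Omega$ over $U$, with its complex structure,
and at $t=1$ it is $Y$. A small perturbation, fixed at $t=0,1$, makes it a
framed submanifold, which is the required bordism.\qed

\noindent\textit{Proof of Theorem \ref{main} (continuation).} Assume (i).
The zeros of $v$ on $\overline U\times\Omega$ project to a compact subset
of $\Omega\setminus\Sing X$. By (C2), near this subset the $X_\nu$ are
eventually manifolds converging smoothly to $X$. So for large $\nu$
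condition ($*$) holds for $X_\nu\cap\Omega$, and the corresponding zero set
$Y_\nu$ is a small deformation of $Y$, together with its stably complex
structure. Claim~\ref{cl3}, applied to both sets, shows that $\tilde X$ and
a resolution of $X_\nu$ have the same class in $MU^{2p}(U)$. The latter
class comes from $MU^{2p}(\C^m)=0$. This proves (ii).

Assume (ii). By (C1) and (C2) it suffices to show that $X\cap W$ is
approximable for every Runge domain $W\subset\subset\Omega$. If $p=1$, the
class of $X$ in $H^2(W;\Z)$ vanishes. Then $X\cap W$ is the divisor of a
holomorphic function, which we approximate by polynomials.

Let $p\ge2$. Choose a compact polyhedron $L$ and an open set $U$ with
$W\subset L\subset U\subset\subset\Omega$, and take $v$ and $Y$ as above.
Let $T\subset\Reg X$ be a compact set containing the projection of $Y$.
Although $Y$ bounds, it need not do so as a framed submanifold of
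$U\times\Reg X$. We shall attach to $X$ a manifold in which it does.

The variety of idempotent matrices of size $2\kappa$ and rank $\kappa$ is
homotopy equivalent to a Grassmannian. Let $G$ be the total space of the
direct sum of its tautological bundle and its normal bundle in the space of
matrices. Then $G$ is a nonsingular affine variety and $TG$ is stably
isomorphic to the tautological bundle. We take $\kappa$ so large that the
map $G\to BU$ classifying $TG$ is $(2k+2)$-connected. In particular, there
is a real analytic map $e:\Reg X\to G$ such that $e^*TG$ is stably
isomorphic to $T\Reg X$. Choose $a,b\ge2m$ so that
$$P_1=X\times\C^a\quad\mbox{and}\quad P_2=G\times\C^b$$
have the same dimension. Let $\omega(y)\in\R^{2m}$ be the vector of real
coordinates of $y\in\C^m$, regarded as a real point of $\C^a$ or $\C^b$.
Then $j_1(y)=(y,\omega(y))$ and $j_2(y)=(e(y),\omega(y))$ are real analytic
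totally real embeddings of $\Reg X$. Their complex normal bundles
$j_i^*TP_i/(T\Reg X\otimes_{\R}\C)$ are stably isomorphic and have rank
$a-k>k$, so they are isomorphic. Complexify the two embeddings and take
holomorphic tubular neighborhoods. This gives a biholomorphism between a
neighborhood of $j_1(T)$ in $\Reg P_1$ and a neighborhood of $j_2(T)$ in
$P_2$ which carries $j_1$ to $j_2$. We identify these neighborhoods and
denote them by $O$, and we write $T'=j_1(T)=j_2(T)$.

On $U\times P_1$, with coordinates $(x,y,w)$, consider the maps
$$f_0=(y-x,\,w),\qquad f_1=(v(x,y),\,w-\omega(y)).$$
The linear homotopy shows that they are equivalent as local maps on
$L\times P_1$. The zero set of $f_1$ is a copy of $Y$ in $U\times T'$,
with the same stably complex structure. Hence $f_1|_{L\times O}$ is also a
local map on $L\times P_2$.

\begin{claim}\label{cl4}
As a local map on $L\times P_2$, the map $f_1$ is null.
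\end{claim}

\noindent\textit{Proof of Claim \ref{cl4}.} By (ii) and Claim~\ref{cl3},
$Y$ is the boundary of a stably complex manifold $C$ of dimension $2k+1$,
and $Y\to U$ extends to a proper map $C\to U$. The framing of $Y$ in
$U\times P_2$ makes $Y\to P_2$ a lift of the map $Y\to BU$ classifying the
stable tangent bundle. Since $P_2\to BU$ is $(2k+2)$-connected, this lift
extends to $C$. By general position we obtain an embedding of $C$ in
$U\times P_2\times[0,1)$, proper over $U$, with boundary $Y\times\{0\}$.
Its normal bundle has a stable framing which extends the framing of $Y$.
The rank $2(m+a)$ of this bundle exceeds $\dim C+1$, so the framing of $Y$
itself extends. The coordinates in a tubular neighborhood of $C$ now give,
over $L$, a deformation of the germ of $f_1$ to the empty map.\qed

Choose compact sets $K_1\subset P_1$ and $K_2\subset P_2$ containing the
projections of the zero sets of the two deformations just constructed. Let
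$\hat P$ be the complex space obtained by gluing
$$P_1\times\{\mathrm{Re}\,t<1/3\},\qquad O\times\C,\qquad
P_2\times\{\mathrm{Re}\,t>2/3\},$$
where $t\in\C$. It is Hausdorff, because its parts
$\{\mathrm{Re}\,t<2/3\}$ and $\{\mathrm{Re}\,t>1/3\}$ are open subsets of
$P_1\times\C$ and $P_2\times\C$ respectively.

\begin{claim}\label{cl5}
The set $(K_1\times\{0\})\cup(T'\times[0,1])\cup(K_2\times\{1\})$ has a
Stein open neighborhood $P\subset\subset\hat P$.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl5}.} In the affine space containing
$P_i$, the set $T'$ is the graph of a continuous map over a compact set of
real points, so it is polynomially convex. It is therefore the zero set of
a smooth nonnegative plurisubharmonic exhaustion of this affine space which
is strictly plurisubharmonic off $T'$ \cite[Theorem 1.3.8]{St}. Add a small
multiple of the squared distance to $j_i(\Reg X)$, cut off outside a
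neighborhood of $T'$. For $i=1$ add also a smooth nonnegative
plurisubharmonic exhaustion of $\Omega$ vanishing on $T$. We get strictly
plurisubharmonic exhaustions $\psi_i\ge0$ of $P_i$ with zero set $T'$. Fix
$\varepsilon>0$ such that both sets $\{\psi_i\le\varepsilon\}$ lie in $O$.

Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2/5]$ and to
$1$ on $[3/5,\infty)$. Let $\beta:\R\to\R$ be smooth, positive on $[0,1]$,
equal to $\varepsilon$ on $[1/4,3/4]$ and negative outside $[-1,2]$, with
$\beta(0)>\max_{K_1}\psi_1$ and $\beta(1)>\max_{K_2}\psi_2$. For $c\ge1$
define on $\hat P$
$$\varphi_c=(1-\theta(\mathrm{Re}\,t))\psi_1+\theta(\mathrm{Re}\,t)\psi_2
-\beta(\mathrm{Re}\,t)+c\,(\mathrm{Im}\,t)^2 .$$
The set $\{\varphi_1\le0\}$ is compact by the choice of $\varepsilon$, and
it contains $\{\varphi_c\le0\}$. The function $\varphi_c$ is strictly
plurisubharmonic on the fibers of $t$. For large $c$ it is therefore
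strictly plurisubharmonic near this compact set. Then $-1/\varphi_c$ is a
strictly plurisubharmonic exhaustion of $P=\{\varphi_c<0\}$, so $P$ is
Stein \cite{N2}. It contains the given set by the choice of $\beta$.\qed

\noindent\textit{Proof of Theorem \ref{main} (end).} The Stein space $P$
has pure dimension $r=k+a+1$ and bounded embedding dimension, so it embeds
as an analytic subset of some $\C^N$ \cite{N1}. Put $n=m+a+1=r+p$. The map
$$f=(f_0,t)=(y-x,\,w,\,t),$$
defined where $\mathrm{Re}\,t<1/3$, is a local map on $L\times P$ with
values in $\C^n$, and it is null. Indeed, the first deformation turns it
into $(f_1,t)$. The maps $(f_1,t-s)$, $0\le s\le1$, are defined on
$L\times(P\cap(O\times\C))$ and have their zeros in
$L\times T'\times[0,1]$. Finally, $(f_1,t-1)$ is null by Claim~\ref{cl4}.
By Claim~\ref{cl5}, all the zeros involved stay in a compact subset of
$L\times P$.

The zero set of $f$ is $\{(x,x,0,0):x\in L\cap X\}$. It is semianalytic,
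hence a subpolyhedron for a suitable triangulation of $L\times P$. Since
$2k\le2n-2$ and $2m+2r\le4n-4$, Lemma~\ref{desusp} applies with $j=2n$. The
resulting map $u$ satisfies the hypotheses of Proposition~\ref{prop} on
$W\times P$. Its zero chain has all coefficients equal to one and projects
isomorphically onto $X\cap W$. Hence $X\cap W$ is approximable.\qed

In the two corollaries, $X$ is an analytic subset of pure dimension $k<m$
of a Runge domain $\Omega\subset\C^m$, with arbitrary singularities.

\begin{corollary}\label{co1}
If $X$ is avoidable, then it is a limit of algebraic sets of pure dimension
$k$ in the sense of holomorphic chains. This applies when\\
(a) $2k\le m$, or\\
(b) $\Omega$ is contractible, or, more generally,\\
(c) every compact subset of $\Omega$ can be deformed in $\Omega$ into
$\Omega\setminus X$.
\end{corollary}

\noindent\textit{Proof.} The set $\Sing X$ is avoidable, and $v$ can be
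chosen without zeros on $\overline U\times X$. Then $Y=\emptyset$, so
Claim~\ref{cl3} gives condition (ii) of Theorem~\ref{main}. The three cases
follow from Lemma~\ref{avoid}.\qed

The main theorems of \cite{B1} and \cite{B2} fall under (c), the
deformation being a translation in the last coordinate.

\begin{corollary}\label{co2}
Suppose that $2k\le m+2$ or $k=m-1$. (One of these holds if $m\le6$.) Then
$X$ is approximable if and only if its class in $H^{2(m-k)}(U;\Z)$ vanishes
for every open $U\subset\subset\Omega$.
\end{corollary}

\noindent\textit{Proof.} If $2k\le m+2$, then $2\dim\Sing X\le m$ and
Theorem~\ref{main} applies. Moreover $2p+2\ge m$. For $K$ as in
(\ref{van}), the Atiyah--Hirzebruch spectral sequence then shows that
$MU^{2p}(K)\to H^{2p}(K;\Z)$ is injective.

The case $k=m-1$ is classical, and sufficiency was recalled above.
Conversely, if hypersurfaces $X_\nu$ converge to $X$, then their local
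Weierstrass polynomials converge. So for large $\nu$ the line bundles of
$X_\nu$ and $X$ are topologically isomorphic over $U$, and the former is
trivial when $X_\nu$ is algebraic.\qed

We finish by showing that the bounds are sharp.

\begin{example}\label{ex1}\rm
Let $1\le p\le j$ and $m\ge2j+1$, and let $K$ be the unit sphere of
$\R^{2j+1}\subset\R^m\subset\C^m$. It is polynomially convex, so it has
arbitrarily small Runge neighborhoods. Let $M\subset K$ be a closed
submanifold whose normal bundle has a complex structure of rank $p$. There
is a smooth map $\phi$ from a neighborhood of $M$ in $K$ to the
tautological bundle over a Grassmannian which is transversal to the zero
section and pulls it back to $M$. Approximate $\phi$ by a real analytic map
and complexify. The preimage of the zero section is a closed complex
submanifold $X(M)$ of codimension $p$ in a thin tubular neighborhood
$\Theta$ of $K$ in $\C^m$. Its class in
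$$MU^{2p}(\Theta)=MU^{2p}(S^{2j})=MU_{2j-2p}$$
is the class of $M$. By Theorem~\ref{main}, in a Runge domain $\Omega$ with
$K\subset\Omega\subset\Theta$, the manifold $X(M)\cap\Omega$ is
approximable if and only if $M$ bounds as a stably complex manifold.

Take $j=p$ and let $M$ be a point. This gives a nonapproximable submanifold
for every pair $(k,m)$ with $m/2<k<m$.

Next take $p\ge2$, $j=p+1$ and $M=S^2$. Give the trivial real normal bundle
of $M$ the complex structure of $\mathcal O(2)\oplus\C^{p-1}$. Then $M$ has
a nonzero Chern number, whereas $H^{2p}(\Theta;\Z)=0$. This gives a
nonapproximable submanifold with zero cohomology class for every pair
$(k,m)$ with $(m+3)/2\le k\le m-2$.
\end{example}

\begin{example}\label{ex2}\rm
The implication (ii)$\Rightarrow$(i) can fail when $2\dim\Sing X=m+1$. Keep
the above notation, with $j$ large, $m=2j+1$ and $p=j-3$. Let
$\Lambda\subset\PP^6$ be the cone over the Veronese surface. Its vertex $o$
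is its only singular point and has link $\R\PP^5$. Embed $\PP^6$ smoothly
in $K$ with a complex normal bundle. Let $\phi$ be the associated map and
let $\rho$ be the tubular retraction onto $\PP^6$. Approximate and
complexify both maps, and put
$$X_1=X(\PP^6)\cap\rho^{-1}(\Lambda).$$
This set has codimension $p$. Its singular locus has dimension $j+1$ and
meets $K$ transversally at one point $x_0$. Choose a $6$-dimensional
$M\subset K$, disjoint from $\PP^6$, whose class in $MU_6$ is opposite to
that of a resolution of $X_1$. For thin $\Theta$, the set
$X=(X_1\cup X(M))\cap\Omega$ satisfies (ii).

Suppose that algebraic sets $X_\nu$ converge to $X$. Near $x_0$ there are
coordinates in which $X$ is the product of the affine Veronese cone in a
ball $B'\subset\C^j$ and a ball $B''\subset\C^{j+1}$. By (C2), for large
$\nu$ every slice $X_\nu\cap(\overline{B'}\times\{z\})$ has smooth boundary
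$\R\PP^5$. No such slice $E$ is nonsingular, by a known argument (cf.\
\cite{EKP}). Otherwise $E$ would be a compact Stein domain of complex
dimension three, so $H^1(E;\Z/2)\to H^1(\R\PP^5;\Z/2)$ would be onto and
$H^4(E;\Z/2)$ would vanish. But the generator of $H^1(\R\PP^5;\Z/2)$ has
nonzero fourth power.

By Sard's theorem, $\Sing X_\nu$ meets almost every slice. By (C2), in a
neighborhood of $K$ it lies close to $\Sing X$. Hence the union of the
$(j+1)$-dimensional components of $\Sing X_\nu$ meets $K$ only near $x_0$,
where it is a branched covering of $B''$ of positive degree. Its
intersection number with $K$ equals this degree up to sign. This is
impossible, because $K$ bounds in $\C^m$.
\end{example}

\end{document}
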